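\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\mathbf 1}
\newcommand{\Att}{\mathrm{Att}}
\newcommand{\GA}{\mathsf{GaussAtt}}
\newcommand{\WA}{\mathsf{WorstAtt}}
\newcommand{\OV}{\mathsf{OV}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\diag}{\mathrm{diag}}
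\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\title{Average-Case Hardness of Attention}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In attention computation, the input consists of matrices $Q,K,V\in\R^{n\times d}$, and the goal is to approximate $\mathrm{softmax}(\beta QK^\top)V$ entrywise. The standard scaling is $\beta=1/\sqrt d$. A line of work starting with Duman Keles, Wijewardena and Hegde [ALT 2023] and Alman and Song [NeurIPS 2023] gives conditional $n^{2-o(1)}$ lower bounds for this problem. These bounds use carefully constructed inputs, and Duman Keles et al.\ asked whether attention is also hard on average.

We answer this question for inputs with independent standard Gaussian entries. Our main result is an unconditional worst-case to average-case reduction that preserves $n$, $d$ and $\beta$. For example:
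\begin{itemize}
\item For $\beta=1/\sqrt d$ and $\log n\le d\le\polylog\,n$, the optimal running time exponent at inverse polynomial error is the same for Gaussian inputs as for worst-case inputs with comparable norms and logits. This holds even if the average-case algorithm succeeds with probability only $n^{-o(1)}$.
\item In the same setting, attention on Gaussian inputs takes $n^{1+o(1)}$ time when $d\le(\log n)^{1+o(1)}$. Under the Orthogonal Vectors Conjecture it requires $n^{2-o(1)}$ time when $d\ge(\log n)^{1+\Omega(1)}$.
\item For $d=\Theta(\log n)$, the temperature threshold that Alman and Song found in the worst case is also the threshold for Gaussian inputs.
\end{itemize}
The proof adapts the counting matrix method that Alman and Guan [CCC 2024] used for kernel density estimation. We evaluate attention at several points on a segment from a random instance to a worst-case instance, and invert a Vandermonde matrix. The key step hides instances that are statistically far from Gaussian inside exactly Gaussian ones, which keeps the cost of this inversion polynomial.
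\end{abstract}

\section{Introduction}

The attention mechanism \cite{VSP17} replaces each of $n$ tokens by a weighted average over all tokens. Computing the weights one at a time takes quadratic time, and this is the main obstacle to running transformers on long sequences. Fine-grained complexity suggests that the quadratic cost cannot be avoided on all inputs. A common reply is that the inputs in these lower bounds are artificial, and that typical inputs may be much easier.

We study this possibility for the most basic model of a typical input, in which all entries are independent standard Gaussians. The usual scaling $1/\sqrt d$ was itself chosen with independent unit-variance entries in mind \cite{VSP17}.

For $Q,K\in\R^{n\times d}$ with rows $q_i,k_j$, and for $\beta>0$, we call the numbers $\beta\ip{q_i}{k_j}$ the \emph{logits}. The kernel matrix $A=A(Q,K)$ and the attention output are
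\[
A[i,j]=e^{\beta\ip{q_i}{k_j}},\qquad \Att(Q,K,V)=\diag(A\bo)^{-1}AV .
\]
We write $\|\cdot\|_\infty$ for the largest absolute value of an entry.

\begin{definition}[Attention on Gaussian inputs, $\GA(n,d,\beta,\eps)$]
The entries of $Q,K,V\in\R^{n\times d}$ are independent $N(0,1)$ variables. An algorithm succeeds if it outputs a matrix $O$ with $\|O-\Att(Q,K,V)\|_\infty\le\eps$. Its success probability is taken over the input and its own coins.
\end{definition}

\begin{definition}[Attention in the worst case, $\WA(n,d,\beta,\eps;B,L)$]
A pair $(Q,K)$ is \emph{$(B,L)$-bounded} if every row has Euclidean norm at most $B\sqrt d$ and every logit lies in $[-L,L]$. Given any such pair and any $V\in[-1,1]^{n\times d}$, output, with probability at least $2/3$, a matrix $O$ with $\|O-\Att(Q,K,V)\|_\infty\le\eps$.
\end{definition}

Throughout, $d\ge\log n$, and $\sigma:=\beta\sqrt d$ is the standard deviation of a logit on Gaussian inputs. A Gaussian pair is $(4,16\sigma\sqrt{\log n})$-bounded with high probability.

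\subsection{Algorithms}

\paragraph{Small logits.} Alman and Song \cite{AS23} replace the exponential by a low-degree polynomial, which makes $A$ close to a matrix of low rank. For $d=O(\log n)$, entries of size $O(1)$ and $\beta=o(1)$, this gives error $1/\poly(n)$ in time $n^{1+o(1)}$. (They fix the scaling $1/d$ and vary the entry bound. Their bound $o(\sqrt{\log n})$ on the entries corresponds to $\beta=o(1)$ here.)

\paragraph{Fixed dimension.} For $d=O(1)$ and any temperature, Gupta et al.\ \cite{GHSXY25} gave a truly subquadratic algorithm. Huang and Chen \cite{HC26} improved the exponent to match the best one known for maximum inner product.

\paragraph{Structured and random inputs.} Algorithms such as KDEformer \cite{ZHDK23} and HyperAttention \cite{HJK24} are fast when certain parameters of the input are small. For closely related problems, randomness is known to help. A planted correlated pair among random vectors can be found in truly subquadratic time \cite{Val15}. For random instances of Orthogonal Vectors and Closest Pair, faster algorithms are known than for the worst case \cite{AAZ25}.

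\subsection{Lower bounds}

Duman Keles, Wijewardena and Hegde \cite{KWH23} proved the first quadratic lower bounds for attention. Alman and Song \cite{AS23} showed hardness for $d=\Theta(\log n)$, $\beta=\Theta(1)$ and $\eps=n^{-C}$, which matches their algorithm. Gupta et al.\ \cite{GHSXY25} reached much smaller dimensions by using large entries. Haverbeck et al.\ \cite{HAP26} strengthened the bound of \cite{AS23} to constant error. All of these results concern worst-case inputs, and \cite[Section 6]{KWH23} poses average-case hardness as an open direction. To our knowledge, no superlinear lower bound was known for attention on inputs with independent, identically distributed entries.

These papers assume the Strong Exponential Time Hypothesis, whose refutation was announced in October 2026 \cite{Ope26,Ant26}. The Orthogonal Vectors Conjecture (OVC) remains open (see \cite{Chu26}), and it suffices for the bounds of \cite{KWH23,AS23,GHSXY25} (see \cite{HC26}). Our main theorem needs no hypothesis, and our lower bounds use only OVC.

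Fine-grained worst-case to average-case reductions are known for polynomials over finite fields \cite{BRSV17}, for counting and parity problems \cite{BBB19,DLV20,DLSV25}, and for linear algebra over finite fields \cite{AGGS22,HS23}. They rely on exact arithmetic, so they do not apply directly to a real-valued function that is only computed approximately.

The starting point of our work is a method from kernel density estimation (KDE), introduced by Alman, Chu, Schild and Song \cite{ACSS20} and sharpened by Alman and Guan \cite{AG24}. One evaluates a kernel sum at several scales. The answers equal a \emph{counting matrix} times a vector of unknowns, and inverting that matrix recovers the unknowns. The precision required is governed by the norm of the inverse, which Alman and Guan bound using Vandermonde determinants and Schur polynomials. Their bounds show that a system of size $O(\log n)$ can cost only a polynomial factor in precision. They use this to prove worst-case lower bounds. We use it to pass from the average case to the worst case.

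\subsection{Our contribution}

\begin{question}
Is attention easier on Gaussian inputs than on worst-case inputs of the same size? For which $d$ and $\beta$ does it require quadratic time on Gaussian inputs?
\end{question}

\paragraph{Worst case versus average case.} Our main theorem is the following reduction. The case of most interest is $u=\Theta(\log n)$.

\begin{theorem}\label{thm:main}
For all $\gamma\in(0,1/14)$ and $B\ge4$ there is a constant $C$ with the following property. Suppose that
\[
\log n\le d\le n^\gamma,\qquad L\ge4B\sigma\sqrt{\log n},\qquad \max\{L,\log n\}\le u\le\polylog\,n,
\]
and put
\[
\Delta=\log\Big(2+\frac d{\log n}\Big),\qquad \Lambda=\log\Big(2+\frac uL\Big),\qquad \eps=e^{-Cu(1+\Delta/\Lambda)}.
\]
If $\GA(n,d,\beta,\eps)$ can be solved in time $T$ with probability at least $n^{-\gamma}$, then $\WA(n,d,\beta,e^{-u};B,L)$ can be solved in time $O(n^{14\gamma}(T+nd))$.
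\end{theorem}

The theorem also holds if the average-case algorithm computes \emph{causal} attention, in which row $i$ averages only over $j\le i$. Hence all our lower bounds for $\GA$ apply to causal attention too.

Let $\Lambda_0=\log(2+(\log n)/\sigma^2)$. When $\Delta=O(\Lambda_0)$, the reduction loses only a polynomial factor in precision, and we obtain an equivalence.

\begin{corollary}\label{cor:equiv}
Suppose $\log n\le d\le n^{o(1)}$, $\sigma=O(\sqrt{\log n})$ and $\Delta=O(\Lambda_0)$. For each $a\ge1$, the following are equivalent.
\begin{enumerate}
\item For all $c\ge4$ and $\delta>0$, $\WA(n,d,\beta,n^{-c};c,c\sigma\sqrt{\log n})$ can be solved in time $O(n^{a+\delta})$.
\item For all $c,\delta>0$, $\GA(n,d,\beta,n^{-c})$ can be solved in time $O(n^{a+\delta})$ with probability $1-o(1)$.
\item For all $c,\delta>0$, $\GA(n,d,\beta,n^{-c})$ can be solved in time $O(n^{a+\delta})$ with probability $n^{-\delta}$.
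\end{enumerate}
\end{corollary}

The hypotheses hold for $\beta=1/\sqrt d$ and $d\le\polylog\,n$. They also hold for $d=\Theta(\log n)$ and $\beta=O(1)$. In the latter case, item 1 covers all inputs with entries of size $O(1)$, which is the problem studied in \cite{AS23}.

\paragraph{Standard scaling.} For $\beta=1/\sqrt d$, the complexity on Gaussian inputs has a sharp threshold in the dimension.

\begin{theorem}\label{thm:standard}
Let $\beta=1/\sqrt d$.
\begin{enumerate}
\item If $\log n\le d\le(\log n)^{1+o(1)}$, then for every $c$, $\GA(n,d,\beta,n^{-c})$ can be solved in time $n^{1+o(1)}$ with probability $1-o(1)$.
\item Assume OVC, and let $(\log n)^{1+\nu}\le d\le n^{o(1)}$ for a constant $\nu>0$. For every $\delta\in(0,1)$ there is a constant $C$ such that no $O(n^{2-\delta})$-time algorithm solves $\GA(n,d,\beta,n^{-C\log d/\log\log n})$ with probability $n^{-\delta/20}$. For $d\le\polylog\,n$, this error is $1/\poly(n)$.
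\end{enumerate}
\end{theorem}

\paragraph{Logarithmic dimension.} The hardness result of \cite{AS23} also carries over to Gaussian inputs.

\begin{theorem}\label{thm:logdim}
Assume OVC. For every $\delta\in(0,1)$ and every constant $\beta>0$, there are $C_1,C_2$ such that no $O(n^{2-\delta})$-time algorithm solves $\GA(n,\lceil C_1\log n\rceil,\beta,n^{-C_2})$ with probability $n^{-\delta/20}$.
\end{theorem}

Table~\ref{tab} collects these results. Section~\ref{sec:hard} treats general $\beta$ and gives a consequence for KDE on random points.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
scaling & dimension & Gaussian inputs\\ \hline
$\beta=1/\sqrt d$ & $d\le(\log n)^{1+o(1)}$ & Easy: every $\eps=1/\poly(n)$\\
$\beta=1/\sqrt d$ & $(\log n)^{1+\Omega(1)}\le d\le\polylog\,n$ & Hard (new): $\eps=n^{-C}$\\
$\beta=1/\sqrt d$ & $(\log n)^{\omega(1)}\le d\le n^{o(1)}$ & Hard (new): $\eps=n^{-C\log d/\log\log n}$\\ \hline
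$\beta=o(1)$ & $d=\Theta(\log n)$ & Easy: every $\eps=1/\poly(n)$\\
$\beta=\Theta(1)$ & $d=C_1\log n$ & Hard (new): $\eps=n^{-C}$\\ \hline
\end{tabular}
\caption{``Easy'' means time $n^{1+o(1)}$, which is achieved by the polynomial method of \cite{AS23}. ``Hard'' means that under OVC, for each $\delta>0$, time $O(n^{2-\delta})$ is impossible for suitable constants $C,C_1$.}\label{tab}
\end{table}

\subsection{Techniques}

It suffices to approximate $A(Q,K)w$ for a worst-case pair $(Q,K)$ and a worst-case vector $w$. Draw Gaussian vectors $g_i,g'_j$ and define
\begin{equation}\label{eq:path}
q_i(\tau)=(1-\tau)g_i+\tau q_i,\qquad k_j(\tau)=(1-\tau)g'_j+\tau k_j,\qquad y_i(\tau)=\sum_j w_je^{\beta\ip{q_i(\tau)}{k_j(\tau)}}.
\end{equation}
At $\tau=0$ the instance is Gaussian, and at $\tau=1$ it is the given one. Interpolation along a random line goes back to Lipton \cite{Lip91}. Aaronson and Arkhipov \cite{AA13} used a path of this form for Gaussian permanents, and its numerical stability has been studied in that literature \cite{BFLL21}.

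The function $y_i$ is close to a polynomial of degree $t=O(u/\Lambda)$. Extrapolating from an interval $[0,\eta]$ to $\tau=1$ multiplies errors by about $\eta^{-t}$. The usual argument keeps the whole instance close to Gaussian in total variation, which forces $\eta\le n^{-\Omega(1)}$. For the standard scaling we have $t=\Theta(\log n/\log\log n)$, so that argument needs superpolynomially small error. It also needs an algorithm that almost never fails. We overcome these difficulties in three steps.

\paragraph{Step 1: Hiding shifted points.} We take $\eta=\Theta((\log n)/d)$. The instance at $\tau=\eta$ is then very far from Gaussian. However, the density of each single row is at most $n^\gamma$ times the Gaussian density. We can therefore spread the rows over about $n^\gamma$ matrices and fill the other positions with decoys, so that every matrix is exactly Gaussian. Changing distributions by rejection sampling is familiar from reductions between planted problems \cite{BBH18}. Here its effect is to reduce the loss to $\eta^{-t}=e^{O(u\Delta/\Lambda)}$.

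\paragraph{Step 2: Removing the decoys.} The decoy keys change both the numerator and the denominator of attention. Moreover, the algorithm expects Gaussian values, so we cannot give the decoys the value zero. We instead run it twice, resampling $V$ along just two directions. In the difference of the outputs, one column holds the desired product and another reveals the denominator. The two runs are conditionally independent and identically distributed, so they succeed together with probability at least the square of the success probability. A direct product argument in the style of Hirahara and Shimizu \cite{HS23}, together with spot checks, then handles success probability $n^{-\gamma}$.

\paragraph{Step 3: Inverting the counting matrix.} As in \cite{AG24}, the evaluations form a Vandermonde system. Since $y_i$ is not a polynomial, its higher Taylor coefficients perturb the system. If we treated this perturbation as noise, it would be multiplied by $\eta^{-t}$, which would overwhelm it. Following \cite{AG24}, we write it in terms of generalized Vandermonde determinants and hence of Schur polynomials. The resulting bound does not depend on $\eta$.

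\subsection{Discussion}

\paragraph{Precision.} As in \cite{AS23,AG24}, the exponent of the error in our lower bounds depends on $\delta$. Polynomially small error is unavoidable here. For $\beta=1/\sqrt d$ and Gaussian inputs, every attention weight is $n^{-1+o(1)}$, so the zero matrix already has error $n^{-1/2+o(1)}$. We do not determine the smallest exponent at which hardness begins. In particular, our results are incomparable with the constant-error worst-case bounds of \cite{HAP26}.

\paragraph{Large dimensions and discrete inputs.} For the standard scaling and $d=(\log n)^{\omega(1)}$, our lower bound needs slightly superpolynomial precision. We leave open whether this is necessary. Step 1 also needs a density, so it does not apply to uniform $\pm1$ entries.

\section{Preliminaries}

\subsection{Notation and assumptions}

Logarithms are natural unless a base is shown, $\|\cdot\|$ is the Euclidean norm, and $\tilde O$ hides factors of $\polylog\,n$. A vector or matrix is \emph{Gaussian} if its entries are independent $N(0,1)$ variables. We write $\varphi$ for the Gaussian density on $\R^d$. We assume that $n$ is sufficiently large, that $\beta\ge1/n$, and that all parameters are computable from $n$ in time $n^{o(1)}$. Note that $\Delta,\Lambda>1$, and that $\Delta\le\log n$ when $d\le n^\gamma$.

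Algorithms run on a randomized word RAM. Inputs are rounded to $\rho$ bits after the binary point, for a sufficiently large $\rho=\polylog\,n$, and outputs have $\polylog\,n$ bits per entry. We describe the reduction in exact real arithmetic. Appendix~\ref{app:bits} shows how to simulate it with polylogarithmic overhead.

\subsection{Orthogonal Vectors}

\begin{problem}[$\OV(n,D)$]
Given $x_1,\dots,x_n,x'_1,\dots,x'_n\in\{0,1\}^D$, decide whether $\ip{x_i}{x'_j}=0$ for some $i,j$.
\end{problem}

\begin{conjecture}[OVC; see \cite{Wil05}]
For every $\delta>0$ there is $c\ge1$ such that no randomized $O(n^{2-\delta})$-time algorithm solves $\OV(n,\lfloor c\log n\rfloor)$.
\end{conjecture}

\subsection{Two elementary estimates}

\begin{lemma}\label{lem:tails}
Let $d\ge\log n$, let $g\in\R^d$ be Gaussian, and fix $x\in\R^d$. Then
\[
\Pr[\|g\|>4\sqrt d]\le n^{-3},\qquad \Pr\big[|\ip gx|>4\|x\|\sqrt{\log n}\big]\le2n^{-8}.
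\]
Consequently, for $d\le n$, with probability $1-O(n^{-2})$ a Gaussian input has a $(4,16\sigma\sqrt{\log n})$-bounded pair $(Q,K)$ and satisfies $\|V\|_\infty\le4\sqrt{\log n}$.
\end{lemma}
\begin{proof}
Since $\E e^{\|g\|^2/4}=2^{d/2}$, the first probability is at most $2^{d/2}e^{-4d}\le n^{-3}$. The second is the usual Gaussian tail bound. For the last claim, condition on $K$ and take a union bound.
\end{proof}

\begin{lemma}\label{lem:ratio}
Suppose all logits lie in $[-L,L]$, $\|V\|_\infty\le1$, and $u\ge\max\{L,\log n\}$. Approximations of $AV$ and $A\bo$ with entrywise error $e^{-4u}$ yield an approximation of $\Att(Q,K,V)$ with entrywise error $e^{-u}$.
\end{lemma}
\begin{proof}
Each output entry has the form $X/Z$ with $|X|\le Z$ and $Z\ge e^{-u}$. If $\hat X,\hat Z$ are the approximations, then $\hat Z\ge Z/2$, and $|\hat X/\hat Z-X/Z|\le2e^{-4u}/\hat Z\le4e^{-3u}\le e^{-u}$.
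\end{proof}

\section{Main reduction}\label{sec:red}

In this section we show how to evaluate the functions $y_i(\tau)$ of \eqref{eq:path} for small $\tau$. Fix $\gamma,B,d,L$ as in Theorem~\ref{thm:main}. Let $\cA$ solve $\GA(n,d,\beta,\eps)$, with or without the causal mask, in time $T$ and with probability at least $n^{-\gamma}$. Put
\[
r=\lceil n^{4\gamma}\rceil,\qquad N=\Big\lfloor\frac n{2r}\Big\rfloor,\qquad m=\lceil n^\gamma\rceil,\qquad \eta=\frac{\gamma\log n}{B^2d},\qquad \eps_1=n^4e^{5L}\eps .
\]

\begin{theorem}\label{thm:eval}
Let $Q,K\in\R^{N\times d}$ have rows of norm at most $B\sqrt d$, let $w\in[-1,1]^N$, and let $\tau\in[0,\eta]$. Given these and independent Gaussian vectors $g_i,g'_j$, one can compute estimates $\hat y_i(\tau)$ for all $i\in[N]$ in time $\tilde O(n^{4\gamma}(T+nd))$. For each $i$,
\[
\Pr\big[|\hat y_i(\tau)-y_i(\tau)|>3m\eps_1\big]\le40n^{-\gamma},
\]
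where the probability is over the vectors $g_i,g'_j$ and the coins of the algorithm.
\end{theorem}

\subsection{From attention to kernel products}

We first handle Gaussian queries and keys. It will be important that the weights may depend on the keys.

\begin{lemma}\label{lem:amp}
There is an algorithm $\cB$ that takes $Q,K\in\R^{N\times d}$ and $w\in[-1,1]^N$, runs in time $\tilde O(n^{2\gamma}(T+nd))$, and outputs an estimate $\hat y$ of $y=A(Q,K)w$ with the following guarantee. If $Q$ and $K$ are Gaussian and $Q$ is independent of $(K,w)$, then for each $i\in[N]$,
\[
\Pr[|\hat y_i-y_i|>3\eps_1]\le10n^{-3\gamma}.
\]
\end{lemma}

\begin{proof}
If $w=0$ we output $0$, so assume $w\ne0$. We write $(\bar Q,\bar K,\bar V)$ for a full-size input to $\cA$. Call a run of $\cA$ \emph{good} if all logits of its input lie in $[-L,L]$ and its output has error at most $\eps$. Since $L\ge16\sigma\sqrt{\log n}$, Lemma~\ref{lem:tails} shows that a run on a Gaussian input is good with probability $\mu\ge n^{-\gamma}/2$.

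\emph{Planting.} For $a\in[r]$, let $J_a=\{(a-1)N+1,\dots,aN\}$ and $I_a=rN+J_a$. Every index in $I_a$ exceeds every index in $J_a$, so the causal mask removes no entry of $I_a\times J_a$. To \emph{plant} $(Q,K)$, choose $a$ uniformly, put $Q$ in rows $I_a$ of $\bar Q$, and put $K$ in rows $J_a$ of $\bar K$. Fill the other rows, and all of $\bar V$, with fresh Gaussians. Let $f(Q,K)$ be the probability that a run on this input is good. We claim that for independent Gaussian $Q,K$,
\begin{equation}\label{eq:sampler}
\Pr[f(Q,K)<\mu/2]\le\frac4{\mu r}\le8n^{-3\gamma}.
\end{equation}
For a Gaussian input, the pairs $z_a=(\bar Q[I_a],\bar K[J_a])$ are independent and identically distributed. Let $F(z_1,\dots,z_r)\in[0,1]$ be the conditional probability of a good run, and let $F_a(z)=\E[F\mid z_a=z]$. Then $f=\frac1r\sum_aF_a$ and $\E f=\mu$. The functions $F_a(z_a)-\mu$ are the projections of $F-\mu$ onto mutually orthogonal subspaces, so $\sum_a\Var F_a\le\Var F\le\mu$. By convexity, $\Var f\le\frac1r\sum_a\Var F_a\le\mu/r$. Chebyshev's inequality gives \eqref{eq:sampler}.

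\emph{One trial.} Fix $(Q,K,w)$ and plant $(Q,K)$. Let $\bar w\in\R^n$ equal $w/\|w\|$ on $J_a$ and zero elsewhere, and let $j_0$ be the first index in $J_a$. Let $\xi$ be the inner product of $\bar w$ with the first column of $\bar V$, and let $\zeta=\bar V[j_0,2]$. Draw fresh $\xi',\zeta'\sim N(0,1)$. Obtain $\bar V'$ from $\bar V$ by adding $(\xi'-\xi)\bar w$ to the first column and replacing the entry $\zeta$ by $\zeta'$. Run $\cA$ on $(\bar Q,\bar K,\bar V)$ and on $(\bar Q,\bar K,\bar V')$, with independent coins. Discard the trial if $|\xi'-\xi|<1/n$ or $|\zeta'-\zeta|<1/n$. This happens with probability at most $2/n$.

The variables $\xi,\zeta$ are the coordinates of $\bar V$ along two orthonormal directions. Condition on $a,\bar Q,\bar K$ and on the component of $\bar V$ orthogonal to these directions. The two runs are then independent and identically distributed. By Jensen's inequality, both are good with probability at least $f(Q,K)^2$. Call the trial \emph{successful} if both runs are good and it is not discarded. If $f(Q,K)\ge\mu/2$, this has probability at least $n^{-2\gamma}/16-2/n\ge n^{-2\gamma}/20$.

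Let $Z_i$ be the softmax denominator of the row of the full input that holds $q_i$. It is the same in both runs. In that row, the first two columns of $\Att(\bar Q,\bar K,\bar V')-\Att(\bar Q,\bar K,\bar V)$ are $(\xi'-\xi)X_i$ and $(\zeta'-\zeta)Y_i$, where
\[
X_i=\frac{y_i}{\|w\|Z_i},\qquad Y_i=\frac{e^{\beta\ip{q_i}{k_1}}}{Z_i}.
\]
In a successful trial, $|X_i|\le1$ and $Y_i\ge e^{-2L}/n$, and the two outputs give estimates $\hat X_i,\hat Y_i$ with error at most $2n\eps$. Replace $\hat Y_i$ by $\max\{\hat Y_i,e^{-2L}/n\}$, which does not increase its error. The trial proposes the candidate
\[
\hat y_i=\|w\|\,e^{\beta\ip{q_i}{k_1}}\,\hat X_i/\hat Y_i\qquad(i\in[N]).
\]
If the trial is successful, then for every $i$,
\[
|\hat y_i-y_i|\le\sqrt n\,e^L\left(\frac{|\hat X_i-X_i|}{\hat Y_i}+\frac{|X_i|\,|\hat Y_i-Y_i|}{Y_i\hat Y_i}\right)\le\sqrt n\,e^L\cdot4n^3e^{4L}\eps\le\eps_1 .
\]

\emph{Spot checks.} Perform $\lceil n^{2\gamma}\log^2n\rceil$ independent trials. For each candidate, sample $\lceil n^{3\gamma}\log^2n\rceil$ uniform indices $i$, and compute each of these $y_i$ directly in time $\tilde O(Nd)$. Accept the candidate if all sampled errors are at most $2\eps_1$. Output the first accepted candidate, or $0$ if there is none. Since $n^{3\gamma}N\le n$, the running time is as claimed.

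Suppose $f(Q,K)\ge\mu/2$. With probability $1-n^{-\omega(1)}$ some trial is successful, and its candidate is accepted. A candidate with error above $3\eps_1$ in more than an $n^{-3\gamma}$ fraction of its entries is accepted with probability at most $e^{-\log^2n}$. Together with \eqref{eq:sampler}, this shows that the expected fraction of output entries with error above $3\eps_1$ is at most $10n^{-3\gamma}$.

Finally, let $\cB$ apply a uniformly random permutation $\pi$ to the rows of $Q$ at the start, and undo it at the end. Since $Q$ is Gaussian and independent of $(K,w)$, the permutation is independent of $(\pi Q,K,w)$. So the failure probability of each fixed entry equals the expected fraction just bounded.
\end{proof}

\subsection{Hiding shifted points}

\begin{lemma}\label{lem:density}
Let $\|x\|\le B\sqrt d$ and $\tau\in[0,\eta]$. Let $\varphi_{\tau,x}$ be the density of $(1-\tau)g+\tau x$, where $g$ is Gaussian. Then $\varphi_{\tau,x}\le m\varphi$ everywhere. Hence
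\[
\psi_{\tau,x}=\frac{m\varphi-\varphi_{\tau,x}}{m-1}
\]
is a probability density. It can be sampled in expected time $\tilde O(d)$.
\end{lemma}
\begin{proof}
Write $z=(1-\tau)g+\tau x$, so that $\varphi_{\tau,x}(z)=(1-\tau)^{-d}\varphi(g)$. By convexity, $\|z\|^2\le\|g\|^2+\tau\|x\|^2$. Since $\tau\le1/2$, we have $(1-\tau)^{-d}\le e^{2\tau d}$. Therefore
\[
\frac{\varphi_{\tau,x}(z)}{\varphi(z)}\le e^{2\tau d+\tau B^2d/2}\le e^{\eta B^2d}=n^\gamma\le m .
\]
To sample from $\psi_{\tau,x}$, draw $z\sim\varphi$ and accept it with probability $1-\varphi_{\tau,x}(z)/(m\varphi(z))$. Each attempt is accepted with probability $1-1/m\ge1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Choose independent uniform colors $\chi(i),\chi'(j)\in[m]$ for all queries and keys. For $a,b\in[m]$, define the following.
\begin{itemize}
\item Row $i$ of $Q^{(a)}$ is $q_i(\tau)$ if $\chi(i)=a$, and a fresh sample from $\psi_{\tau,q_i}$ otherwise.
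\item Row $j$ of $K^{(b)}$ is $k_j(\tau)$ if $\chi'(j)=b$, and a fresh sample from $\psi_{\tau,k_j}$ otherwise.
\item Entry $j$ of $w^{(b)}$ is $w_j$ if $\chi'(j)=b$, and $0$ otherwise.
\end{itemize}
Fix $a$ and $b$. The rows of $Q^{(a)}$ are independent, and row $i$ has density $\frac1m\varphi_{\tau,q_i}+\frac{m-1}m\psi_{\tau,q_i}=\varphi$. So $Q^{(a)}$ is Gaussian, and likewise $K^{(b)}$ is Gaussian. Moreover, $Q^{(a)}$ is independent of $(K^{(b)},w^{(b)})$. Thus Lemma~\ref{lem:amp} applies to each of the $m^2$ triples $(Q^{(a)},K^{(b)},w^{(b)})$, and we run $\cB$ on all of them.

Each key has exactly one color and every decoy has weight zero, so
\[
y_i(\tau)=\sum_{b=1}^m\Big(A\big(Q^{(\chi(i))},K^{(b)}\big)\,w^{(b)}\Big)_i .
\]
Let $\hat y_i(\tau)$ be the corresponding sum of estimates. Its error is at most $3m\eps_1$ unless entry $i$ fails in one of the $m^2$ calls. By a union bound, this has probability at most $10m^2n^{-3\gamma}\le40n^{-\gamma}$.
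\end{proof}

\section{Schur polynomials and the counting matrix}\label{sec:schur}

For $x=(x_0,\dots,x_{t+1})$, let $\mathcal V(x)=\prod_{\ell<\ell'}(x_{\ell'}-x_\ell)$ be the Vandermonde determinant. We need the two classical descriptions of a Schur polynomial only for shapes with one row; see \cite[Sections 7.10 and 7.15]{Sta99}. For every integer $j>t$, they give
\begin{equation}\label{eq:schur}
\det\big[\,1,\ x_\ell,\ \dots,\ x_\ell^{\,t},\ x_\ell^{\,j}\,\big]_{0\le\ell\le t+1}=\mathcal V(x)\,s_{(j-t-1)}(x),
\end{equation}
where $s_{(j-t-1)}(x)$ is the sum of all $\binom j{t+1}$ monomials of degree $j-t-1$ in $x$.

Fix $t\ge1$ and $\eta\in(0,1/2]$. Our nodes, counting matrix and extrapolation weights are
\[
\tau_\ell=\frac{\ell\eta}t,\qquad M=\big[\tau_\ell^{\,j}\big]_{0\le\ell,j\le t},\qquad \theta^\top=\bo^\top M^{-1}.
\]
If $F$ is a polynomial of degree at most $t$, then $M^{-1}$ maps its values at the nodes to its coefficients. Hence $\sum_\ell\theta_\ell F(\tau_\ell)=F(1)$ for such $F$.

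\begin{lemma}\label{lem:extra}
We have $\|\theta\|_1\le(2e/\eta)^t$. Moreover, if $F$ is entire and $|F(z)|\le H$ on a circle $|z|=R\ge4$, then
\[
\Big|F(1)-\sum_{\ell=0}^t\theta_\ell F(\tau_\ell)\Big|\le H\,(2/R)^t .
\]
\end{lemma}
\begin{proof}
By Lagrange's formula, $\theta_\ell=\prod_{\ell'\ne\ell}(1-\tau_{\ell'})/(\tau_\ell-\tau_{\ell'})$. Therefore
\begin{equation}\label{eq:l1}
\|\theta\|_1\le\Big(\frac t\eta\Big)^t\sum_{\ell=0}^t\frac1{\ell!\,(t-\ell)!}=\Big(\frac t\eta\Big)^t\frac{2^t}{t!}\le\Big(\frac{2e}\eta\Big)^t .
\end{equation}
Let $E_j=1-\sum_\ell\theta_\ell\tau_\ell^{\,j}$, so that $E_j=0$ for $j\le t$. For $j>t$, apply \eqref{eq:schur} with $x=(\tau_0,\dots,\tau_t,1)$. Subtracting $\sum_\ell\theta_\ell\cdot(\text{row }\ell)$ from the last row turns that row into $(0,\dots,0,E_j)$. So the determinant equals $E_j\det M$. Since $\mathcal V(x)=\det M\cdot\prod_\ell(1-\tau_\ell)$, we obtain
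\[
E_j=s_{(j-t-1)}(\tau_0,\dots,\tau_t,1)\prod_{\ell=0}^t(1-\tau_\ell),\qquad\text{and so}\qquad 0\le E_j\le\binom j{t+1}\le2^j .
\]
By Cauchy's estimate, the $j$-th Taylor coefficient of $F$ at $0$ has modulus at most $HR^{-j}$. The error is therefore at most $H\sum_{j>t}(2/R)^j\le H(2/R)^t$.
\end{proof}

\section{Worst case versus average case}

We now combine the previous two sections.

\begin{proposition}\label{prop:product}
Under the hypotheses of Theorem~\ref{thm:main}, let $(Q,K)$ be any $(B,L)$-bounded pair with $n$ rows, and let $w\in[-1,1]^n$. Then $A(Q,K)w$ can be computed to entrywise error $e^{-4u}$, with probability at least $1-n^{-2}$, in time $\tilde O(n^{12\gamma}(T+nd))$.
\end{proposition}

\begin{proof}
Split the queries and the keys into $O(n^{4\gamma})$ blocks of size $N$, padding with zero vectors and zero weights. Consider one block of queries and one block of keys. Set $t=\lceil900u/\Lambda\rceil=O(u)$. Draw the vectors $g_i,g'_j$ once, and apply Theorem~\ref{thm:eval} with these same vectors at each of the nodes $\tau_0,\dots,\tau_t$. Our estimate of the desired value $y_i(1)$ is $\sum_\ell\theta_\ell\hat y_i(\tau_\ell)$.

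\emph{Truncation error.} By Lemma~\ref{lem:tails} and the assumption $L\ge4B\sigma\sqrt{\log n}$, with probability $1-O(n^{-2})$ all of the numbers
\[
\beta\ip{g_i}{g'_j},\qquad\beta\ip{g_i}{k_j},\qquad\beta\ip{q_i}{g'_j},\qquad\beta\ip{q_i}{k_j}
\]
lie in $[-L,L]$. Extend the inner product bilinearly to complex vectors. Then for $|z|\ge1$,
\[
|\beta\ip{q_i(z)}{k_j(z)}|\le L(|1-z|+|z|)^2\le9L|z|^2 .
\]
Take $R=4e^{\Lambda/2}$, so that $9LR^2=144(2L+u)\le432u$. The function $y_i$ is entire, and $|y_i(z)|\le ne^{432u}\le e^{433u}$ on $|z|=R$. Lemma~\ref{lem:extra} gives
\[
\Big|y_i(1)-\sum_\ell\theta_\ell y_i(\tau_\ell)\Big|\le e^{433u-\Lambda t/2}\le e^{-10u}.
\]

\emph{Evaluation error.} Fix $i$. With probability at least $1-40(t+1)n^{-\gamma}=1-o(1)$, all $t+1$ estimates $\hat y_i(\tau_\ell)$ have error at most $3m\eps_1\le e^{10u}\eps$. Since $\Delta>1$, there is a constant $\kappa=\kappa(\gamma,B)\ge1$ with
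\[
\log(2e/\eta)=\log(2eB^2/\gamma)+\log(d/\log n)\le\kappa\Delta .
\]
As $\Delta\le u$, Lemma~\ref{lem:extra} gives $\|\theta\|_1\le e^{\kappa\Delta t}\le e^{\kappa u(1+900\Delta/\Lambda)}$. Choose $C=900\kappa+20$. Then the evaluation errors contribute at most $\|\theta\|_1e^{10u}\eps\le e^{-10u}$.

\emph{Combining the blocks.} Each entry of the block product thus has error at most $2e^{-10u}$ with probability $1-o(1)$. Repeat the procedure independently $O(\log n)$ times and take entrywise medians. With probability at least $1-n^{-2}$, all entries for all pairs of blocks then meet this bound. Summing over the blocks of keys gives error at most $2ne^{-10u}\le e^{-4u}$. In total we use Theorem~\ref{thm:eval} $\tilde O(n^{8\gamma})$ times, which gives the running time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:product} to $\bo$ and to the $d\le n^\gamma$ columns of $V$, and then use Lemma~\ref{lem:ratio}. The time is $\tilde O(n^{13\gamma}(T+nd))$.
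\end{proof}

We will use the following observation several times. If $\sigma=O(\sqrt{\log n})$, $L=\Theta(\sigma\sqrt{\log n})$ and $u=\Theta(\log n)$, then
\begin{equation}\label{eq:lambda}
\Lambda=\log\big(2+\Theta(\sqrt{\log n}/\sigma)\big)=\Theta(\Lambda_0).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Item 1 implies item 2 by Lemma~\ref{lem:tails}, after dividing $V$ by $4\sqrt{\log n}$ and boosting the success probability with medians. Item 2 clearly implies item 3. Assume item 3, and fix $c\ge4$ and $\delta\in(0,1)$. Apply Theorem~\ref{thm:main} with $\gamma=\delta/16$, $B=c$, $L=4c\sigma\sqrt{\log n}$, and $u=c'\log n$, where the constant $c'\ge c$ is large enough that $u\ge L$. By \eqref{eq:lambda}, $\Delta/\Lambda=O(1)$, so $\eps=1/\poly(n)$. Item 3 supplies an algorithm with $T=O(n^{a+\gamma})$ and success probability $n^{-\gamma}$. The resulting worst-case algorithm takes time $O(n^{a+\delta})$.
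\end{proof}

\section{Hardness from Orthogonal Vectors}\label{sec:hard}

For the standard scaling we need worst-case instances whose logits are much smaller than $\log n$. We obtain them by combining the usual block encoding of $\OV$ (see, e.g., \cite{DLV20}) with the Gaussian counting matrix of \cite[Section 5.1]{AG24}. We include the short proof.

\begin{lemma}\label{lem:ov}
Let $1\le D\le d/2$, $h=\lfloor\log_2(d/D)\rfloor$ and $P=\lceil D/h\rceil$. Then $\OV(n,D)$ reduces, in time $n\cdot\poly(d,\log n)$, to computing $P+1$ products $A(Q,K)\bo$ to entrywise error $\frac13(\beta/2e)^P$, where each pair $(Q,K)$ is $(1,\beta P)$-bounded.
\end{lemma}

\begin{proof}
Pad the input vectors with zeros and split them into $P$ blocks of $h$ bits. Use $P2^h\le d$ coordinates, one for each pair consisting of a block and a string in $\{0,1\}^h$. In each block, let $a_i\in\{0,1\}^d$ mark all strings that are orthogonal to that block of $x_i$. Let $b_j\in\{0,1\}^d$ mark the single string that equals that block of $x'_j$. Then $\ip{a_i}{b_j}\in\{0,\dots,P\}$ counts the blocks in which $x_i$ and $x'_j$ are orthogonal. Put $W[p,i]=\#\{j:\ip{a_i}{b_j}=p\}$. We must decide whether $W[P,i]>0$ for some $i$.

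For $\ell=0,\dots,P$, take queries $(\ell/P)a_i$ and keys $b_j$. This pair is $(1,\beta P)$-bounded. With $z_\ell=e^{\beta\ell/P}$, entry $i$ of its product with $\bo$ is $\sum_{p=0}^Pz_\ell^{\,p}\,W[p,i]$. Thus $W[P,i]$ is the leading coefficient of a polynomial whose values at $z_0,\dots,z_P$ we know approximately. It is the linear combination of these values with weights $\prod_{\ell'\ne\ell}(z_\ell-z_{\ell'})^{-1}$. Since $|z_\ell-z_{\ell'}|\ge\beta|\ell-\ell'|/P$, the calculation in \eqref{eq:l1} bounds the $\ell_1$ norm of the weights by $(2e/\beta)^P$. So we obtain the integer $W[P,i]$ with error at most $1/3$, and rounding recovers it.
\end{proof}

\begin{theorem}\label{thm:general}
Assume OVC. Suppose $\omega(\log n)\le d\le n^{o(1)}$, $\sigma=O(\sqrt{\log n})$ and $\Delta=\Omega(\Lambda_0)$. For every $\delta\in(0,1)$ there is a constant $C$ such that no $O(n^{2-\delta})$-time algorithm solves $\GA(n,d,\beta,n^{-C\Delta/\Lambda_0})$ with probability $n^{-\delta/20}$.
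\end{theorem}

\begin{proof}
Let $c$ be the constant that OVC provides for $\delta/3$, and apply Lemma~\ref{lem:ov} with $D=\lfloor c\log n\rfloor$. Since $d/\log n\to\infty$, we have $h=\Theta(\Delta)$ and $P=O((\log n)/\Delta)=o(\log n)$. Also,
\[
\log(2e/\beta)=\log(2e\sqrt d/\sigma)\le\log(2e)+(\Delta+\Lambda_0)/2=O(\Delta).
\]
Hence $(2e/\beta)^P\le\poly(n)$. Take $\gamma=\delta/20$, $B=4$ and $L=16\sigma\sqrt{\log n}$, and note that $\beta P\le L$. Take $u=c'\log n$, where the constant $c'\ge1$ is large enough that $u\ge L$ and $e^{-4u}\le\frac13(\beta/2e)^P$.

By \eqref{eq:lambda}, the error required in Theorem~\ref{thm:main} is at least $n^{-C\Delta/\Lambda_0}$ for a suitable constant $C$. Suppose that an algorithm as in the statement exists. Then Proposition~\ref{prop:product} computes all $P+1$ products with probability $1-o(1)$, in time
\[
\tilde O\big(n^{3\delta/5}(n^{2-\delta}+nd)\big)=O(n^{2-\delta/3}).
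\]
This contradicts the choice of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
Here $\sigma=1$ and $\Lambda_0=\Theta(\log\log n)$. If $d\le(\log n)^{1+o(1)}$, then $\Delta=o(\Lambda_0)$, and Theorem~\ref{thm:upper} applies. If $d\ge(\log n)^{1+\nu}$, then $\Delta=\Theta(\log d)=\Omega(\Lambda_0)$, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logdim}]
Choose $c,D,\gamma,B$ as in the proof of Theorem~\ref{thm:general}, and let $C_1=2c$. Then $D\le d/2$ and $P\le D=O(\log n)$, so $(2e/\beta)^P\le\poly(n)$. Let $L=\max\{16\sigma\sqrt{\log n},\beta P\}=O(\log n)$, and choose $u=O(\log n)$ as before. Since $\Delta=O(1)$ and $\Lambda>1$, Theorem~\ref{thm:main} requires only error $n^{-C_2}$ for a constant $C_2$. The running time calculation is unchanged.
\end{proof}

We finish with a consequence for KDE. The bandwidth below is the typical distance between the points.

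\begin{corollary}
Assume OVC, and let $(\log n)^{1+\nu}\le d\le n^{o(1)}$ for a constant $\nu>0$. For Gaussian $Q,K\in\R^{n\times d}$, let $G[i,j]=e^{-\|q_i-k_j\|^2/(2d)}$. For every $\delta\in(0,1)$ there is a constant $C$ such that no $O(n^{2-\delta})$-time algorithm has the following guarantee: for a set of pairs $(Q,K)$ of measure at least $n^{-\delta/25}$, and for every $w\in\R^n$, it approximates $Gw$ to entrywise error $n^{-C}\|w\|_1$ with probability $2/3$.
\end{corollary}

\begin{proof}
Let $\beta=1/d$, so that both $\Delta$ and $\Lambda_0$ are $\Theta(\log d)$. We have
\[
A=\diag\big(e^{\|q_i\|^2/(2d)}\big)\;G\;\diag\big(e^{\|k_j\|^2/(2d)}\big).
\]
On the event of Lemma~\ref{lem:tails}, the diagonal entries are at most $e^8$ and the logits lie in $[-16,16]$. Using $O(d\log n)$ calls, medians and Lemma~\ref{lem:ratio}, such an algorithm would solve $\GA(n,d,\beta,n^{-\Omega(C)})$ in time $n^{2-\delta+o(1)}$ with probability at least $n^{-\delta/25}/2$. For large $C$, this contradicts Theorem~\ref{thm:general} applied with $0.9\delta$.
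\end{proof}

\appendix

\section{Upper bound: the polynomial method}

The algorithm in this section is that of \cite{AS23}. We only calculate its cost for our parameters. At inverse polynomial error it complements Theorem~\ref{thm:general}, which gives hardness when $\Delta=\Theta(\Lambda_0)$ and $d=\omega(\log n)$.

\begin{theorem}\label{thm:upper}
Suppose $\log n\le d\le n^{o(1)}$, $\sigma=O(\sqrt{\log n})$ and $\Delta=o(\Lambda_0)$. For every $c$, $\GA(n,d,\beta,n^{-c})$ can be solved in time $n^{1+o(1)}$ with probability $1-o(1)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:tails}, we may assume that all logits are at most $L=16\sigma\sqrt{\log n}$ in absolute value and, after rescaling, that $\|V\|_\infty\le1$. Choose $u=\Theta(\log n)$ with $u\ge\max\{L,(c+1)\log n\}$. Let $R=e^\Lambda=2+u/L$ and $t=\lceil9u/\Lambda\rceil$. On $[-L,L]$, the Taylor polynomial of the exponential of degree $t$ has error at most
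\[
\sum_{j>t}\frac{L^j}{j!}\le R^{-t}e^{RL}\le e^{-9u+3u}=e^{-6u}.
\]
Applying this polynomial to the logits gives a matrix with an explicit factorization of inner dimension $\binom{d+t}t\le(e(1+d/t))^t$. We have $1+d/t\le\Lambda e^\Delta$. Also $t=O((\log n)/\Lambda)$, because $\beta\ge1/n$ implies $\Lambda=O(\log n)$. So the logarithm of the inner dimension is
\[
O\Big(\frac{1+\Delta+\log\Lambda}{\Lambda}\,\log n\Big).
\]
This is $o(\log n)$, since $1<\Delta=o(\Lambda)$ by \eqref{eq:lambda}. We can therefore compute $AV$ and $A\bo$ to error $ne^{-6u}\le e^{-4u}$ in time $n^{1+o(1)}$. Lemma~\ref{lem:ratio} completes the proof.
\end{proof}

\section{Finite precision}\label{app:bits}

We simulate the reduction with working precision $\rho'$, a sufficiently large power of $\log n$, and couple the simulation with the exact process. Stop each use of rejection sampling after $\log^2n$ attempts. This changes the process with probability $n^{-\omega(1)}$.

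In the exact process, each input passed to $\cA$ is distributed as a Gaussian input. Except with probability $n^{-\omega(1)}$, all numbers that occur have magnitude at most $2^{\polylog\,n}$. Here the acceptance probabilities in Lemma~\ref{lem:density} are computed from their logarithmic density ratios, which are quadratic polynomials. Every divisor is at least $2^{-\polylog\,n}$ in absolute value. For $\xi'-\xi$, $\zeta'-\zeta$ and $\hat Y_i$ this holds by construction, and for $\|w\|$ it holds because $w$ is nonzero and has $\rho$-bit entries. Apart from the calls to $\cA$, each number is obtained from the inputs and the samples by a bounded number of layers of arithmetic operations, exponentials, square roots, medians, and sums or products of many terms. It can therefore be computed to error $2^{-\rho'/2}$ with polylogarithmic overhead, provided that the discontinuous steps agree.

There are four discontinuous steps before the final rounding in Lemma~\ref{lem:ov}, which has constant slack. The first three are the comparison with a uniform variable in rejection sampling, the test that discards a trial, and the rounding of an input of $\cA$ to $\rho$ bits. In each of them, the exact quantity lies within $2^{-\rho'/2}$ of a discontinuity with probability $O(2^{\rho-\rho'/2})=n^{-\omega(1)}$. For the rounding step, this is because each entry is distributed as $N(0,1)$. By a union bound over polynomially many steps, with probability $1-n^{-\omega(1)}$ the algorithm $\cA$ receives exactly the same bits in the simulation as in the exact process.

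The fourth step is the spot check. The proof of Lemma~\ref{lem:amp} uses only that an error of at most $\eps_1$ passes and an error above $3\eps_1$ fails. Both statements remain true at working precision. The remaining numerical errors are absorbed by the gap between $2ne^{-10u}$ and $e^{-4u}$ in Proposition~\ref{prop:product}.

\end{document}
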